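# Local well-posedness of the physical vacuum problem for a heat-conducting inviscid gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence, uniqueness and continuous dependence for the Euler–Fourier system with a moving gas–vacuum boundary. The result holds in every dimension $n\ge2$, without symmetry or smallness, for conormally smooth compatible data whose density vanishes like any positive power of the distance to the boundary.

## 1. Introduction

An ideal gas that conducts heat but has no viscosity satisfies, in the domain $\Omega(t)$ it occupies,
$$
D_t\rho+\rho\operatorname{div}u=0,\qquad \rho D_tu+\nabla(\rho\theta)=0,\qquad \rho(c_vD_t\theta+\theta\operatorname{div}u)=\kappa\Delta\theta. \tag{1}
$$
Here $D_t=\partial_t+u\cdot\nabla$, and $c_v,\kappa>0$ are constants. The gas is surrounded by vacuum: $\partial\Omega(t)$ moves with the fluid, and $\rho=\theta=0$ on it.

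The condition $\theta=0$ is forced. If $D_tu$ and $\nabla\theta$ are bounded, so is $\theta\nabla\log\rho$, and $\rho$ cannot vanish where $\theta>0$. We work in the *physical vacuum* regime $\theta\simeq\operatorname{dist}(\cdot,\partial\Omega(t))$, which is the behaviour selected by Hopf's lemma (compare [14]). We take $\rho\simeq\operatorname{dist}^\alpha$ with any $\alpha>0$.

### Previous results

* **Vacuum, no heat conduction.** Well-posedness is due to Coutand–Shkoller [3] and Jang–Masmoudi [10], and at low regularity to Ifrim–Tataru [9]. Variable entropy was treated by Geng–Li–Wang–Xu [4] in one dimension and by S. Liu–Luo [12] in general.
* **Heat conduction, density bounded below.** Luo–Zeng [15] proved a priori estimates for the zero Mach number model with a free surface. Gu–Wang [6] proved well-posedness of (1) with positive exterior pressure, and the low Mach number limit.
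* **Vacuum, heat conduction and viscosity.** X. Liu–Yuan [13] proved local existence and uniqueness.

To my knowledge, no well-posedness theorem was known for the vacuum problem for (1), even under symmetry. The transported entropy of the first group, the lower bounds on $\rho,\theta$ of the second, and the smoothing of $u$ in the third are all missing.

### Results

Let $B\subset\mathbb R^n$ be the unit ball, $\Gamma=\partial B$ and $w=(1-|y|^2)/2$. Write $\partial$ for the gradient in $y$. Let $\eta(t):B\to\Omega(t)$ be the flow map, and set
$$\Theta=\theta\circ\eta,\qquad s=\log(\rho/\theta^\alpha)\circ\eta,$$
$$J=\det D\eta,\qquad g=D\eta^TD\eta,\qquad h=\kappa Jg^{-1},\qquad \nabla=(D\eta)^{-T}\partial .$$
Then (1) becomes
$$
\begin{gathered}
\eta_{tt}+(\alpha+1)\nabla\Theta+\Theta\nabla s=0,\qquad J\Theta^\alpha e^s=\mu,\\
P_\eta\Theta:=\mu\,(c_v\partial_t+J_t/J)\Theta-\partial\cdot(h\,\partial\Theta)=0,\qquad\Theta|_\Gamma=0 .
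\end{gathered}\tag{2}
$$
The function $\mu(y)=w^\alpha e^{m(y)}$ is fixed by the data.

The letter $Z$ denotes $\partial_t$ or a rotation $y_i\partial_l-y_l\partial_i$. It acts on tensors by Lie derivative. A *conormal derivative* is a $Z$ or a $w\partial_i$. Let $\|f\|_{k,j}$ be the sum of the sup norms on $[0,T]\times B$ of all conormal derivatives of order $\le j$ of $f,\partial f,\dots,\partial^kf$. Put
$$\mathcal A^k=\{f:\|f\|_{k,j}<\infty\text{ for all }j\},$$
and let $\mathcal A^k(B)$ consist of the time-independent elements. Functions in $\mathcal A^2$ are $C^{1,1}$ up to $\Gamma$, are smooth inside, and have smooth traces. Smoothness up to $\Gamma$ cannot be expected, since $\Delta\theta$ behaves like $w^{\alpha+1}$.

*Data* are $(\eta,\eta_t,\Theta,s)|_{t=0}=(\eta_0,\eta_1,\Theta_0,s_0)\in\mathcal A^2(B)$, where $\eta_0$ is an embedding of $\bar B$ with $J>0$, and $\Theta_0\simeq w$. Then $m\in\mathcal A^1(B)$. In the open ball, (2) determines all time derivatives $\eta_l,\Theta_l,s_l$ at $t=0$. The data are *compatible* if these all lie in $\mathcal A^2(B)$ and $\Theta_l|_\Gamma=0$. This is clearly necessary for a solution in $\mathcal A^2$ to exist.

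**Theorem 1.** *Let $n\ge2$ and $\alpha,c_v,\kappa>0$. For all compatible data there are $T>0$ and a solution $(\eta,\Theta,s)\in\mathcal A^2$ of (2) on $[0,T]$ such that each $\eta(t)$ is an embedding and $\Theta\simeq w$. It is unique in this class. If a sequence of compatible data converges to compatible data, with all $\eta_l,\Theta_l,s_l$ converging in $\mathcal A^2(B)$, then the solutions exist on a common interval and converge in $\mathcal A^2$.*

In particular the free boundary is $C^\infty$ in space and time. Compatibility does not restrict the initial shape, the boundary velocity, the boundary heat flux or the interior values:

**Theorem 2.** *Let $\eta_0:\bar B\to\bar\Omega_0$ be a smooth orientation-preserving diffeomorphism. Let $u_0,\theta_0,s_0\in C^\infty(\bar\Omega_0)$ with $\theta_0\simeq\operatorname{dist}(\cdot,\partial\Omega_0)$. For small $\varepsilon$, these functions can be changed within distance $\varepsilon$ of the boundary, by $O(\varepsilon)$ in $C^1\times C^1\times C^0$, so that they give compatible data.*

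Data of finite regularity and self-gravitation are not treated here.

### Method

The starting point is the idea of Luo and Zeng [15]. If the temperature is constant on a material boundary, all its material derivatives vanish there, and hence so does $\Delta\theta$. One can therefore differentiate the heat equation along fields that preserve the Dirichlet condition. The resulting parabolic energies are added to a boundary energy of Christodoulou–Lindblad type [2], weighted by the inverse Taylor coefficient. The other derivatives are recovered elliptically.

At a vacuum this idea gives more: $\Delta\theta$ vanishes to order $\alpha+1$. Moreover, (2) gives $D_tu=-(\alpha+1)\nabla\theta$ on the boundary. So the boundary moves like a water wave whose pressure is $(\alpha+1)\theta$, and the physical vacuum condition is its Taylor sign condition. We split the linearized problem into this surface wave, a degenerate acoustic system and a Dirichlet heat equation. The weight $w^{\alpha+1}$ closes the estimates among the three.

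We also use Alinhac's good unknowns [1], and we follow Lindblad [11] in using rotations and a Nash–Moser scheme around a formal solution. Conormal spaces were used for viscous vacuum problems in [7].

## 2. Tools and conventions

Near $\Gamma$ we use coordinates $(w,\omega)$, where $\omega$ are local coordinates of $y/|y|$. For a vector field $X$, we write $Xf=X\cdot\partial f$ and $X^w=Xw$. The norm of $L^2_\gamma=L^2(B,w^\gamma dy)$ is $\|\cdot\|_{(\gamma)}$, and that of $H^r(\Gamma)$ is $|\cdot|_r$. Let $\mathcal F^k\subset\mathcal A^k$ consist of the *flat* functions, those vanishing to infinite order at $t=0$. We extend them by zero to $t<0$.

### Smoothing and interpolation

In a boundary chart, the conormal derivatives are generated by the commutative group
$$T_pf=f(t-p_0,e^{-p_1}w,\omega-p').$$
In an interior chart use translations. Take a Schwartz function $\phi(p)$ supported in $p_0\ge0$, with integral one and all higher moments zero (see [16]). Take a cutoff $\chi$ of small support, equal to $1$ near $0$. After a partition of unity, define
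$$S_Nf=\int N^{n+1}\phi(Np)\chi(p)\,T_pf\,dp .$$
These operators preserve $\mathcal F^k$. For $i\le j$, integration by parts and Taylor's formula give
$$\|S_Nf\|_{k,j}\lesssim N^{j-i}\|f\|_{k,i},\qquad \|f-S_Nf\|_{k,i}\lesssim N^{i-j}\|f\|_{k,j}. \tag{3}$$
The interpolation inequalities in $j$ follow, also on $\mathcal A^k$ by Seeley extension in $t$. So do the usual tame estimates for products and compositions. We use "smooth tame" in the sense of Hamilton [8].

### Tame bookkeeping

Fix compatible data. By Borel's lemma there is $(\eta^*,\Theta^*,s^*)\in\mathcal A^2$ on a short interval $[0,T_0]$ with the prescribed time derivatives at $t=0$ and with $\Theta^*|_\Gamma=0$. Put $U^*=(\eta^*,s^*)$. We consider $U=(\eta,s)\in U^*+\mathcal F^2$ with $\|U-U^*\|_{2,d_0}$ small, and set
$$K_j=1+\|U\|_{2,j+d_0}.$$
Constants in $\lesssim$ may depend on $j$ but not on $U$. By interpolation, $K_iK_l\lesssim K_{i+l}$.

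A *coefficient of class $k$* is a function $c$, depending on $U$, with $\|c\|_{k,j+3}\lesssim K_j$ for all $j$. Only finitely many tame functions of $U$ occur as coefficients, and we take $d_0$ large enough for all of them. The symbol $\mathcal O(f,f',\dots)$ is a linear combination with coefficients of class $0$. On $\Gamma$, its coefficients are traces of coefficients of class $1$.

For any of our spatial norms $\|\cdot\|_*$, put
$$[f]_{*,j}=\sum_{|I|\le j}K_{j-|I|}\|Z^If\|_* .$$
Leibniz' rule gives
$$[cf]_{*,j}\lesssim[f]_{*,j},\qquad \sum_{|I|\le j}K_{j-|I|}\,\big\|[Z^I,c]Zf\big\|_*\lesssim[f]_{*,j}. \tag{4}$$

For a linear problem with right side $F$, let $\|F\|_j$ be the $j$-th norm of the space containing $F$, and put $M_j=\|F\|_j+K_j\|F\|_0$. Then $K_iM_l\lesssim M_{i+l}$. *For a quantity $f$ built from the solution, the statement $f\in w^\lambda\mathcal A^k$ includes the bound $\|w^{-\lambda}f\|_{k,j}\lesssim M_{j+d}$, with $d$ independent of $j$.*

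The following operations preserve such bounds. Each is used a bounded number of times.

**(E1)** $\mathcal A^k$ is an algebra, stable under conormal derivatives, and $w\mathcal A^k\subset\mathcal A^{k+1}$. If $f\in\mathcal A^{k+1}$ vanishes on $\Gamma$, then $f/w=\int_0^1f_w(rw)\,dr\in\mathcal A^k$.

**(E2)** Suppose $f$ lies in some $w^{-N}\mathcal A^0$ and $\partial_wf\in w^\lambda\mathcal A^0$. If $\lambda<-1$, then $f\in w^{\lambda+1}\mathcal A^0$. If $\lambda>-1$, then $f$ has a smooth trace and $f-f|_\Gamma\in w^{\lambda+1}\mathcal A^0$. This follows by integrating in $w$.

**(E3)** A linear ODE in $t$ with coefficients of class $k$, zero data and forcing in $w^\lambda\mathcal A^k$ has its solution in $w^\lambda\mathcal A^k$. This follows from Gronwall's inequality.

**(E4)** If all $Z^If$ and all $\partial_t^i(w\partial)^kf$ lie in $L^2_tL^2_\gamma$, then $f\in w^{-(\gamma+1)/2}\mathcal A^0$. Indeed, in the variables $(t,\log w,\omega)$ the two families together control the $H^j$ norm of $w^{(\gamma+1)/2}f$, and Sobolev embedding applies.

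### Galerkin approximation

In $B$ we use the spaces $w^{\alpha+6}\cdot\{\text{polynomials of degree}\le N\}$. They approximate any $f\in C_c^\infty(B)$, by approximation of $f/w^{\alpha+6}$ in $C^1$. On $\Gamma$ we use eigenspaces of the Laplacian on functions and one-forms.

All these spaces are rotation invariant, so the Galerkin equations can be differentiated along $Z$. All right sides are flat, so no initial terms arise. Uniform bounds for every $Z^I$ therefore yield solutions with the same bounds.

## 3. Eliminating the temperature

Write $P=P_\eta$. For later use, note that
$$PZ^I\zeta=Z^IP\zeta+w^\alpha\mathcal C+\partial\cdot\mathcal C'. \tag{5}$$
Here $\mathcal C$ involves $Z^{I'}\zeta$ with $|I'|\le|I|$, and $\mathcal C'$ involves $\partial Z^{I'}\zeta$ with $|I'|<|I|$. Both are estimated as in (4).

**Lemma 3.** *For $F\in\mathcal F^0$ there is $\zeta\in\mathcal F^2$ with $P\zeta=F$, $\zeta|_\Gamma=0$ and $\|\zeta\|_{2,j}\lesssim M_{j+d}$. Solutions with zero data are unique on each $[0,T']$ in the class $\zeta,\zeta_t\in L^2_tH_0^1$.*

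*Proof.* Test (5) with $Z^I\zeta$. Treat $\mathcal C$ by Gronwall's inequality and $\mathcal C'$ by induction on $|I|$. This gives uniqueness, and a solution with $\int[\zeta]^2_{H^1,j}\,dt\lesssim M_j^2$.

On a Whitney ball write $y=y_0+\ell y'$, with $\ell=w(y_0)/4$ and $|y'|<2$. Derivatives in $y'$ are comparable to conormal derivatives. In these variables the equation is
$$h:\partial^2\zeta=\mathcal O(\zeta,\zeta_t,\partial\zeta,F).$$
Use interior elliptic regularity, with induction on the number of spatial derivatives and then of time derivatives. This bounds all derivatives of order $\le j$ by the pure time derivatives of $\zeta,\partial\zeta$ of order $\le j$ and by $F$, with the weights $K$ of (4). Summing over a Whitney cover and using (E4), we get $\zeta,\partial\zeta\in w^\lambda\mathcal A^0$ for a fixed non-integer $\lambda<0$.

Near $\Gamma$ the equation reads
$$\partial_w^2\zeta=\mathcal O(\zeta,\zeta_t,\partial\zeta,\partial_\omega\partial\zeta,P\zeta). \tag{6}$$
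By (E2), we may replace $\lambda$ by $\min(\lambda+1,0)$. After finitely many steps $\lambda=0$, and then (6) gives $\zeta\in\mathcal A^2$. ∎

The function $P_\eta\Theta^*$ is flat. So we may define
$$\Theta[\eta]=\Theta^*-P_\eta^{-1}(P_\eta\Theta^*),$$
where $P_\eta^{-1}$ is the operator of Lemma 3. From now on $\Theta=\Theta[\eta]$, so that $P_\eta\Theta=0$.

**Lemma 4.** *The maps $\eta\mapsto\Theta$ and $\eta\mapsto\nabla\Theta$ are smooth tame with values in $\mathcal A^2$.*

*Proof.* The family $P_\eta:\mathcal A^2\to\mathcal A^0$ is smooth tame. Lemma 3 and the identity $P_\eta^{-1}-P_{\eta'}^{-1}=P_\eta^{-1}(P_{\eta'}-P_\eta)P_{\eta'}^{-1}$ give the first claim.

Since $\Theta$ and $\Theta_t$ vanish on $\Gamma$,
$$\Xi:=\kappa J\,\nabla\cdot\nabla\Theta=\mu(c_v\Theta_t+\Theta J_t/J)\in w^{\alpha+1}\mathcal A^0\subset\mathcal A^1. \tag{7}$$
Thus $V=\nabla\Theta\in\mathcal A^1$ has $\nabla\cdot V\in\mathcal A^1$ and $\nabla\wedge V=0$. These relations express $\nabla w\cdot\partial_wV$ and $\nabla w\wedge\partial_wV$, and hence $\partial_wV$, in terms of $\Xi$ and $\partial_\omega V$ with coefficients in $\mathcal A^1$. This gives the second claim. ∎

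After shrinking $T_0$ and the neighbourhood of $U^*$, the function $q=\Theta/w\in\mathcal A^1$ is bounded below. Define
$$\mathcal P=(\alpha+1)\nabla\Theta+\Theta\nabla s,\qquad \Phi(U)=\big(\eta_{tt}+\mathcal P,\ \ s+\log J+\alpha\log q-m\big).$$
By Lemma 4 and (E1), $\Phi$ is smooth tame with values in $\mathcal F^2\times\mathcal F^1$. System (2) is $\Phi(U)=0$. The next two sections prove the following.

**Proposition 5.** *For $F=(F_1,F_2)\in\mathcal F^2\times\mathcal F^1$, the equation $\Phi'(U)(\xi,\dot s)=F$ has a solution in $\mathcal F^2$ with $\|(\xi,\dot s)\|_{2,j}\lesssim M_{j+d}$. If $F=0$ on $[0,T']$, then every solution in $\mathcal F^2$ vanishes on $[0,T']$.*

## 4. Energy estimates for the linearized system

### 4.1 Good unknowns

Let $\dot\Theta$ be the variation of $\Theta$. Put
$$X=(D\eta)^{-1}\xi,\qquad\vartheta=\dot\Theta-X\Theta,\qquad\sigma=\dot s-Xs,\qquad \delta X=w^{-\alpha}\partial\cdot(w^\alpha X).$$
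The variation of $J$ is $\partial\cdot(JX)$, and that of $\nabla f$ is $\nabla(\dot f-Xf)+X\nabla f$. Hence the variation of $\partial\cdot(h\partial\Theta)$ is $\partial\cdot(h\partial\vartheta)+\partial\cdot(\Xi X)$. The linearized system is therefore
$$X_{tt}+B_1X_t+B_0X+g^{-1}\big((\alpha+1)\partial\vartheta+\vartheta\,\partial s+\Theta\,\partial\sigma\big)=f, \tag{L1}$$
$$\sigma+\alpha\vartheta/\Theta+\delta X+\Lambda\cdot X=F_2, \tag{L2}$$
$$P\vartheta=\mathcal S[X],\qquad \vartheta=-qX^w\ \text{ on }\Gamma. \tag{L3}$$
Here $f=(D\eta)^{-1}F_1$. The matrices $B_1=2(D\eta)^{-1}D\eta_t$ and $B_0=(D\eta)^{-1}D(\eta_{tt}+\mathcal P)$ have class $1$, and $\Lambda=\partial\log(Jq^\alpha e^s)$ has class $0$. The source is
$$\mathcal S[X]=\partial\cdot(\Xi X)-\mu(c_v\partial_t+J_t/J)(X\Theta)-\mu\Theta\,\partial_t\big(J^{-1}\partial\cdot(JX)\big).$$
By (7) and $\mu\Theta=w^{\alpha+1}e^mq$,
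$$\mathcal S[X]=\partial\cdot\big(w^{\alpha+1}\mathcal O(X,X_t)\big)+w^\alpha\mathcal O(X,X_t). \tag{8}$$

### 4.2 The splitting

Let $\partial_\nu=-h\,\partial w\cdot\partial$ be the outward flux operator on $\Gamma$. Let $\mathcal H\psi$ solve $\partial\cdot(h\,\partial\mathcal H\psi)=0$ with trace $\psi$, and put $\mathsf N=1+\partial_\nu\mathcal H$. The operator $\mathsf N$ is symmetric, and $\langle\mathsf N\psi,\psi\rangle\simeq|\psi|_{1/2}^2$. For $1/2\le r\le3/2$,
$$\mathcal H:H^r(\Gamma)\to H^{r+1/2}(B)\ \text{is bounded},\qquad \mathsf N:H^r(\Gamma)\to H^{r-1}(\Gamma)\ \text{is an isomorphism}. \tag{9}$$
The endpoints are the $H^1$ and $H^2$ theories of the Dirichlet and Robin problems with Lipschitz coefficients [5, Ch. 2]. The rest follows by interpolation.

These operators depend smoothly on the Lipschitz matrix $h$, because they are obtained by inverting an operator linear in $h$. They are also equivariant under rotations. By the chain rule, their $i$-fold commutators with the $Z$'s act between the spaces in (9) with norm $\lesssim K_{i-1}$.

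The acoustic energy will not control the trace of $X$. We therefore introduce that trace as a separate unknown $b$, and identify it with $X|_\Gamma$ in Section 5. It should satisfy the restriction of (L1):
$$b_{tt}+B_1b_t+B_0b+g^{-1}\big((\alpha+1)\partial\vartheta+\vartheta\,\partial s\big)=f\quad\text{on }\Gamma. \tag{10}$$
Put $\psi=-qb^w$ and $\beta=g(b,\cdot)|_{T\Gamma}$. The map $b\mapsto(\psi,\beta)$ is pointwise invertible.

Let $a$ be the Euclidean harmonic extension of $b^w$. Write
$$\vartheta=\mathcal H\psi+\zeta,\qquad X=Y+X^\flat,\qquad X^\flat=-a\,y,\qquad \sigma=\pi-R,$$
where $R=\alpha\vartheta/\Theta+\delta X^\flat+\Lambda\cdot X^\flat-F_2$. Since $X^\flat w=(1-2w)a$, the singular terms of $R$ combine:
$$R=\alpha z/\Theta+\mathcal O(a,\partial a)-F_2,\qquad z:=\vartheta+qa,\qquad z|_\Gamma=0. \tag{11}$$

We solve for $(\zeta,\psi,\beta,Y,\pi)$. Equation (L3) becomes
$$P\zeta=\mathcal S[X]-\mu(c_v\partial_t+J_t/J)\mathcal H\psi,\qquad\zeta|_\Gamma=0. \tag{S1}$$
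Apply $dw$ to (10), and pair (10) with tangent vectors using $g$. This shows that (10) is equivalent to
$$
\begin{aligned}
\mathfrak e\,\psi_{tt}+\mathsf N\psi&=\mathcal O(\psi,\psi_t)+\mathcal O(\beta,\beta_t)+p_1,\\
\beta_{tt}+(\alpha+1)d_\Gamma\psi&=\mathcal O(\psi,\psi_t,\beta,\beta_t)+p_2,
\end{aligned}\tag{S2}
$$
where $p_1=-\partial_\nu\zeta+\mathcal O(f)$ and $p_2=\mathcal O(f)$. The weight
$$\mathfrak e=\frac{\kappa J}{(\alpha+1)q}>0$$
is the inverse Taylor coefficient. Finally, (L1) and (L2) become
$$Y_{tt}+B_1Y_t+B_0Y+\Theta g^{-1}\partial\pi=G,\qquad\pi+\delta Y+\Lambda\cdot Y=0, \tag{S3}$$
with
$$G=f-X^\flat_{tt}-B_1X^\flat_t-B_0X^\flat-g^{-1}\big((\alpha+1)\partial\vartheta+\vartheta\,\partial s-\Theta\,\partial R\big).$$

### 4.3 The three estimates

In the next three lemmas, the right sides are flat and have all $Z$-derivatives in the indicated spaces.

**Lemma 6 (heat).** *The solution of*
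$$P\zeta=\partial\cdot(w^{\alpha+1}A)+w^\alpha A',\qquad\zeta|_\Gamma=0,$$
*splits as $\zeta=\zeta_1+\zeta_2$, with both parts in $L^2_tH^1_0$ and*
$$\int_0^t\Big([\partial\zeta_1]^2_{(-\alpha-3),j}+[\zeta_2]^2_{H^2,j}\Big)\lesssim\int_0^t[A,A']^2_{(\alpha-1),j}.$$

*Proof.* For a large constant $C_*$, solve
$$P\zeta_1+C_*w^{-2}\zeta_1=\partial\cdot(w^{\alpha+1}A)+w^\alpha A',\qquad P\zeta_2=C_*w^{-2}\zeta_1 .$$
Test the first equation with $w^{-\alpha-3}\zeta_1$. The term in which a derivative hits the weight is absorbed when $C_*$ is large. By Cauchy–Schwarz,
$$\frac d{dt}\int\mu w^{-\alpha-3}\zeta_1^2+c\,\|\partial\zeta_1\|^2_{(-\alpha-3)}+c\,\|\zeta_1\|^2_{(-\alpha-5)}\lesssim\|A,A'\|^2_{(\alpha-1)}+\int\mu w^{-\alpha-3}\zeta_1^2 .$$
Since $Zw=0$, the same test applies to $Z^I\zeta_1$. In (5), treat $\mathcal C$ by Gronwall's inequality and $\mathcal C'$ by induction on $|I|$.

In particular, $w^{-2}\zeta_1$ and its $Z$-derivatives are controlled in $L^2_tL^2_{-\alpha}$. Apply $Z^I$ to the second equation and test with $\partial_tZ^I\zeta_2$. The energy is $\int h\,\partial Z^I\zeta_2\cdot\partial Z^I\zeta_2$, and the dissipation is comparable to $\|\partial_tZ^I\zeta_2\|^2_{(\alpha)}$. The source and $w^\alpha\mathcal C$ are handled by Cauchy–Schwarz and Poincaré's inequality.

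In the term $\int\mathcal C'\cdot\partial_t\partial Z^I\zeta_2$, integrate by parts in time. Here $\mathcal C'_t$ is bounded by the energies of order $\le|I|$, and $\mathcal C'=\int_0^t\mathcal C'_t$. Gronwall's inequality then bounds both energy and dissipation. Finally, $H^2$ regularity for the Dirichlet problem, with induction on $|I|$, gives the bound for $\zeta_2$. ∎

We define $\partial_\nu\zeta:=\partial_\nu\zeta_2$. A function in $H^1\cap L^2_{-\alpha-3}$ has zero trace. So this definition does not depend on the splitting, and it agrees with the usual one when $\zeta\in L^2_tH^2$.

**Lemma 7 (surface waves).** *System (S2) has a smooth flat solution, and*
$$\mathcal E_j^\Gamma:=[\psi]_{1,j}^2+[\psi_t]_{1/2,j}^2+[\beta,\beta_t]_{0,j}^2\ \lesssim\int_0^t\big([p_1]^2_{1/2,j}+[p_2]^2_{0,j}\big).$$

*Proof.* For $i=0,1$ we estimate
$$E=|\psi|^2_{(i+1)/2}+|\psi_t|^2_{i/2}+|\beta,\beta_t|^2_{(i-1)/2}.$$
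Multiply the first equation by $\mathsf m_i\psi_t$, where $\mathsf m_0=1$ and $\mathsf m_1=\mathfrak e^{-1}\mathsf N$. Up to $O(E)$, the left side is half the time derivative of
$$\langle\mathfrak e\psi_t,\psi_t\rangle+\langle\mathsf N\psi,\psi\rangle\quad(i=0),\qquad \langle\mathsf N\psi_t,\psi_t\rangle+\langle\mathfrak e^{-1}\mathsf N\psi,\mathsf N\psi\rangle\quad(i=1).$$
By (9), these quantities are equivalent to the $\psi$ part of $E$. Since $|\mathsf m_i\psi_t|_{-i/2}\lesssim E^{1/2}$, the terms $\mathcal O(\psi,\psi_t)+p_1$ contribute $O(E+|p_1|^2_{i/2})$.

The second equation gives
$$|\beta_{tt}|_{(i-1)/2}\lesssim E^{1/2}+|p_2|_0 .$$
This bounds the $\beta$ part of $E$ by a time integral. It also gives the same bound for $|L_t|_{(i-1)/2}$, where $L=\mathcal O(\beta,\beta_t)$ is the remaining term of the first equation. Now
$$\int_0^t\langle L,\mathsf m_i\psi_t\rangle=\langle L,\mathsf m_i\psi\rangle(t)-\int_0^t\big(\langle L_t,\mathsf m_i\psi\rangle+\langle L,(\partial_t\mathsf m_i)\psi\rangle\big).$$
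Both $\mathsf m_i\psi$ and $(\partial_t\mathsf m_i)\psi$ are $O(E^{1/2})$ in $H^{(1-i)/2}$, and $L=\int_0^tL_t$. Hence
$$E(t)\lesssim\int_0^t\big(E+|p_1|^2_{i/2}+|p_2|_0^2\big).$$

After applying $Z^I$, treat $Z^IL$ like $L$. The commutators $[Z^I,\mathfrak e]\psi_{tt}$ and $[Z^I,\mathsf N]\psi$ are bounded in $H^{i/2}$ by the energies of order $\le|I|$. This follows from (4), from the commutator bounds after (9) with $r=1+i/2$, and from the fact that rotations span $T\Gamma$.

The case $i=0$ applies to the Galerkin approximations and gives a smooth solution. The case $i=1$, applied to that solution, gives the estimate. ∎

**Lemma 8 (sound waves).** *System (S3) has a distributional solution with*
$$\mathcal E^B_j:=[Y,Y_t]^2_{(\alpha-1),j}+[\pi]^2_{(\alpha),j}\lesssim\int_0^t[G]^2_{(\alpha-1),j}.$$
*The estimate for $j=0$ holds for every solution with $Y\in\mathcal F^1$ and $\pi\in\mathcal F^0$.*

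*Proof.* With $V=Y_t$, write the system as
$$q^{-1}g\,(V_t+B_1V+B_0Y-G)+w\,\partial\pi=0,\qquad\pi_t+\delta V+(\Lambda\cdot Y)_t=0 .$$
Test the first equation with $V$ in $L^2_{\alpha-1}$ and the second with $\pi$ in $L^2_\alpha$. The terms with spatial derivatives add up to $\int\partial\cdot(w^\alpha\pi V)$. This is zero for bounded $\pi$ and $V$, because $\alpha>0$. The remaining error terms are $O(\mathcal E_0^B+\|G\|^2_{(\alpha-1)})$.

The operators $w\partial$ and $\delta$ commute with $Z$, and (4) bounds all other commutators. Galerkin approximation finishes the proof. ∎

### 4.4 Solving the coupled system

Let $\alpha'=\min(\alpha,1)$. We use three standard facts.

* The fractional Hardy inequality gives $H^{1/2}(B)\subset L^2_{\alpha'-1}\subset L^2_{\alpha-1}$, since $\alpha'>0$.
* Hardy's inequality gives $\|z/w\|_{(\alpha'-1)}\lesssim\|\partial z\|_{(\alpha'-1)}$ for $z\in H_0^1$.
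* Euclidean harmonic extension commutes with $Z$ and maps $H^r(\Gamma)$ to $H^{r+1/2}(B)$ for $r\ge0$. Interior estimates give $\|w\partial^2a\|_{(\alpha-1)}\lesssim\|\partial a\|_{(\alpha-1)}$.

By (11),
$$G=\mathcal O\big(f,\ w\partial F_2,\ a,\ a_t,\ a_{tt},\ \partial a,\ w\partial^2a,\ \vartheta,\ \partial\vartheta,\ z/w\big).$$
The first equation of (S2) bounds $\psi_{tt}$ in $L^2(\Gamma)$, and hence $a_{tt}$ in $H^{1/2}(B)$. By (9), $\partial\mathcal H\psi$ is bounded in $H^{1/2}(B)$ by $|\psi|_1$. Therefore
$$[G]^2_{(\alpha-1),j}\lesssim\mathcal E_j^\Gamma+[\partial\zeta_1]^2_{(-\alpha-3),j}+[\zeta_2]^2_{H^2,j}+M_j^2. \tag{12}$$
The trace theorem gives
$$[p_1]_{1/2,j}+[p_2]_{0,j}\lesssim[\zeta_2]_{H^2,j}+M_j. \tag{13}$$
Put $\mathcal E_j=\mathcal E_j^\Gamma+\mathcal E_j^B$. By (8), the right side of (S1) has the form required in Lemma 6, with $A,A'=\mathcal O(X,X_t,\mathcal H\psi,\partial_t\mathcal H\psi)$. Thus
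$$[A,A']^2_{(\alpha-1),j}\lesssim\mathcal E_j. \tag{14}$$

We construct the solution as a series. For term $0$, take $\zeta=0$ and solve (S2) and then (S3) with the given $F$. For term $l+1$, solve (S1) with the right side computed from term $l$, and then solve (S2) and (S3) with $F=0$. Lemmas 6–8 and (12)–(14) give
$$\mathcal E_j^{(0)}\lesssim M_j^2,\qquad\mathcal E_j^{(l+1)}(t)\le C_j\int_0^t\mathcal E_j^{(l)}.$$
So the series converges factorially for every $j$. Its sum solves (S1)–(S3), and $\mathcal E_j\lesssim M_j^2$.

The resulting $(X,\sigma,\vartheta)$ solves the differential equations (L1)–(L3) in the open ball, and
$$\int_0^{T_0}[X,\sigma,\vartheta,\partial\vartheta]^2_{(\alpha-1),j}\,dt\lesssim M_j^2. \tag{15}$$

**Uniqueness in Proposition 5.** Let $(\xi,\dot s)\in\mathcal F^2$ be a solution. Then $X,\sigma\in\mathcal F^1$, and $\vartheta=\dot\Theta-\xi\cdot\nabla\Theta\in\mathcal F^2$ by Lemma 4. So (10) holds with $b=X|_\Gamma$. The associated quantities solve (S1)–(S3), with $\zeta\in L_t^2H^2$, $Y\in\mathcal F^1$ and $\pi\in\mathcal F^0$.

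If $F=0$ on $[0,T']$, the estimates above give $\mathcal E_0(t)\lesssim\int_0^t\mathcal E_0$ there. Hence the solution vanishes on $[0,T']$.

## 5. Recovering the remaining derivatives

### Step 1: conormal regularity with a fixed weight

On a Whitney ball use the variable $y'$ of Lemma 3, and put $\tau=\vartheta/\ell$ and $\tilde g=(\ell/\Theta)g$. In this step $\partial=\partial_{y'}$. The equations give
$$
\begin{aligned}
\text{(a)}\quad&h:\partial^2\tau=\mathcal O(\tau,\tau_t,\partial\tau,X,X_t,\partial X,\partial X_t),\\
\text{(b)}\quad&\partial\cdot X=\mathcal O(X,\sigma,\tau,F_2),\\
\text{(c)}\quad&\partial_t^2\operatorname{curl}(\tilde gX)=\partial_t\operatorname{curl}\mathcal O(X)+\operatorname{curl}\mathcal O(X,f)+\mathcal O(\tau,\partial\tau),\\
\text{(d)}\quad&\partial\sigma=\mathcal O(X,X_t,X_{tt},\tau,\partial\tau,f).
\end{aligned}
$$
Here (a) is (L3), (b) is (L2), and (d) is (L1). To get (c), multiply (L1) by $\tilde g$ and take the curl, which removes $\sigma$. The bounds on the coefficients do not depend on the ball.

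Fix $j$. We bound in $L^2_{t,y'}$ the derivatives $\partial_t^i\partial^k$ of $X$ and $\tau$ for $i+k\le j$, with weight $K_{j-i-k}$. At the same time we bound those of $\sigma$ for $i+k\le j-1$, with weight $K_{j-1-i-k}$. The starting quantities are the time derivatives of $X,\sigma,\tau,\partial\tau$, which (15) controls.

We pass from $k$ to $k+1$ spatial derivatives as follows, shrinking the ball slightly and inducting on $i$.

1. If $k\ge1$, apply $\partial_t^i\partial^{k-1}$ to (a). The right side has at most $k$ spatial derivatives and total order at most $j$. Elliptic regularity gives the bound for $\tau$.
2. Integrate (c) twice in time, and apply $\partial_t^i\partial^k$ to the result and to (b). The operator $X\mapsto(\partial\cdot X,\operatorname{curl}(\tilde gX))$ has injective symbol. Every term on the right that is not yet controlled stands under a time integral. Cut off and mollify in $y'$; Friedrichs' lemma bounds the commutators by controlled terms. The div–curl estimate and Gronwall's inequality give the bound for $X$.
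3. If $i+k+1\le j-1$, apply $\partial_t^i\partial^k$ to (d). The right side has total order at most $j$ and is now controlled. This gives the bound for $\sigma$.

Sum the squared estimates over a Whitney cover with weights $\ell^{n+\alpha+1}$. By (15) and (E4), for some fixed $\lambda<0$,
$$X,\ \sigma,\ \vartheta,\ \partial_y\vartheta\in w^\lambda\mathcal A^0. \tag{$H_\lambda$}$$
Decrease $\lambda$ so that neither $\lambda$ nor $\lambda+\alpha$ is an integer. The rest of the argument takes place in a thin collar of $\Gamma$.

### Step 2: removing the weight

Assume $(H_\lambda)$ with $\lambda\le0$ and $\lambda\ne-1,-1-\alpha$. Put $\lambda'=\min(\lambda+1,0)$. Note that $b$ is smooth, and $X^\flat$ is smooth up to $\Gamma$.

(i) By (6), (8) and (E2), $\vartheta,\partial\vartheta\in w^{\lambda'}\mathcal A^0$.

(ii) Since $z$ has zero trace, (E2) gives $z\in w^{\lambda+1}\mathcal A^0$. Hence $R,\pi\in w^\lambda\mathcal A^0$, and the second equation of (S3) gives
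$$\partial_w(w^\alpha Y^w)\in w^{\alpha+\lambda}\mathcal A^0 .$$
If $\alpha+\lambda>-1$, the trace of $w^\alpha Y^w$ is zero, because $Y\in L^2_{\alpha-1}$ whereas $w^{-\alpha}\notin L^2_{\alpha-1}$. In either case, (E2) gives $Y^w\in w^{\lambda+1}\mathcal A^0$.

(iii) Pair (L1) with the vectors $\partial_\omega$ using $g$. Then $\sigma$ occurs only through $\Theta\,\partial_\omega\sigma\in w^{\lambda+1}\mathcal A^0$. The component $X^w$ is known from (ii), so this is an ODE in $t$ for the tangential components of $X$. By (E3), $X\in w^{\lambda'}\mathcal A^0$.

(iv) Now (L1) gives $w\,\partial_w\sigma\in w^{\lambda'}\mathcal A^0$.

For $\lambda<-1$, these four statements and (E2) prove $(H_{\lambda+1})$. After finitely many steps we reach $\lambda\in(-1,0)$. Then (i) and (iii) give $X,\vartheta,\partial\vartheta\in\mathcal A^0$, and (6) gives $\vartheta\in\mathcal A^2$.

It follows that $\zeta\in L^2_tH^2$, so $\partial_\nu\zeta$ is the usual flux and (10) holds. Extend $b$ independently of $w$. The difference of the two sides of (10) then belongs to $\mathcal A^1$ and vanishes on $\Gamma$. So $W=X-b$ satisfies
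$$W_{tt}+B_1W_t+B_0W+\Theta g^{-1}\partial\sigma\in w\mathcal A^0. \tag{16}$$
By (ii), $W^w\in w^{\lambda+1}\mathcal A^0$. Arguments (iii) and (iv), applied to (16), give $W\in w^{\lambda+1}\mathcal A^0$ and $\partial_w\sigma\in w^\lambda\mathcal A^0$. Thus $(H_0)$ holds.

Repeating this with $\lambda=0$ gives $W\in w\mathcal A^0$ and $\partial_w\sigma\in\mathcal A^0$. We have proved
$$X,\sigma\in\mathcal A^1,\qquad\vartheta\in\mathcal A^2,\qquad X|_\Gamma=b .$$

### Step 3: the second normal derivative

Define $\xi=D\eta\,X$, $\dot s=\sigma+Xs$ and $\dot\Theta=\vartheta+\xi\cdot\nabla\Theta$. These lie in $\mathcal A^1$, and $\dot\Theta|_\Gamma=0$. They solve the linearization of (2) in the open ball. In particular,
$$\dot s+\nabla\cdot\xi+\alpha\dot\Theta/\Theta=F_2 .$$

We have $\nabla\Theta=\Theta_w\nabla w+\Theta_\omega\nabla\omega$ with $\Theta_\omega\in w\mathcal A^1$, and $\nabla\Theta\in\mathcal A^2$. Hence, modulo $\mathcal A^1$,
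$$\Theta_w\,\nabla\cdot\xi\equiv\nabla\Theta\cdot\partial_w\xi\equiv\partial_w\dot\Theta .$$
Also $\Theta_w/\Theta-1/w\in\mathcal A^0$ and $\dot\Theta\in w\mathcal A^0$. It follows that $\varphi:=\partial_w\dot\Theta+\alpha\dot\Theta/w\in\mathcal A^1$. Therefore
$$\dot\Theta=w\int_0^1r^\alpha\varphi(rw)\,dr\in w\mathcal A^1\subset\mathcal A^2,$$
and so $\xi\cdot\nabla\Theta$ and $\xi\cdot\mathcal P$ belong to $\mathcal A^2$.

Next linearize the identity $\mathcal P\cdot\partial_\omega\eta=(\alpha+1)\partial_\omega\Theta+\Theta\,\partial_\omega s$, and use $\xi_{tt}+\dot{\mathcal P}=F_1$. This gives
$$\xi_{tt}\cdot\partial_\omega\eta+\xi\cdot\partial_\omega\mathcal P=F_1\cdot\partial_\omega\eta+\partial_\omega(\xi\cdot\mathcal P)-(\alpha+1)\partial_\omega\dot\Theta-\dot\Theta\,\partial_\omega s-\Theta\,\partial_\omega\dot s .$$
The right side is in $\mathcal A^2$. The vectors $\nabla\Theta,\partial_\omega\eta$ form a frame of class $2$, and $\xi\cdot\nabla\Theta\in\mathcal A^2$. So this is an ODE for $\xi\cdot\partial_\omega\eta$ to which (E3) applies with $k=2$. Hence $\xi\in\mathcal A^2$.

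By uniqueness in Lemma 3, $\dot\Theta=\Theta'[\eta]\xi$. By Lemma 4, the variation of $\nabla\Theta$ is therefore in $\mathcal A^2$. In the equation $\xi_{tt}+\dot{\mathcal P}=F_1$, every term other than $\Theta\nabla\dot s$ is now in $\mathcal A^2$. So $\Theta\nabla\dot s\in\mathcal A^2$ as well. It vanishes on $\Gamma$, and (E1) gives $\dot s\in\mathcal A^2$.

All the functions constructed are flat, and each step lost a fixed number of conormal derivatives. This proves Proposition 5. ∎

## 6. Proof of Theorem 1

We use the following form of the Nash–Moser theorem.

**Theorem (Saint Raymond [17]).** *Let $E$ and $E'$ be intersections of decreasing scales of Banach spaces, and let $E$ have smoothing operators satisfying (3). Let $\mathcal G$ be a $C^2$ map from $\{v\in E:\|v\|_{3d}<\varepsilon_0\}$ to $E'$. Suppose that $\mathcal G'(v)$ has a right inverse $\Psi(v)$ and that, for all $j\ge d$,*
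$$\|\mathcal G(v)\|_j\le C_j(1+\|v\|_{j+d}),\qquad\|\Psi(v)F\|_j\le C_j\big(\|F\|_{j+d}+\|v\|_{j+d}\|F\|_{2d}\big),$$
$$\|\mathcal G'(v)v_1\|_{2d}\le C\|v_1\|_{3d},\qquad\|\mathcal G''(v)(v_1,v_2)\|_{2d}\le C\|v_1\|_{3d}\|v_2\|_{3d}.$$
*If $\|\mathcal G(0)\|_{2d}$ is small enough in terms of $d$, $\varepsilon_0$ and the constants, then $\mathcal G$ has a zero.*

**Existence.** Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Take $E=\mathcal F^2$ and $E'=\mathcal F^2\times\mathcal F^1$ on $[0,T_0]$, and define
$$\mathcal G(v)=\Phi(U^*+v)-\big(1-\chi(t/T)\big)\Phi(U^*).$$
Since $\Phi(U^*)$ is flat, $\mathcal G(0)\to0$ in every norm as $T\to0$. By Section 3 and Proposition 5, the other hypotheses hold for large $d$, uniformly in $T$.

For small $T$ we obtain $v$ with $\Phi(U^*+v)=0$ on $[0,T]$. Together with $\Theta[\eta]$, this solves (2) with the given data, and $\Theta\simeq w$. For small $t$, the map $\eta(t)$ is $C^1$-close to $\eta_0$, so it is an embedding.

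**Uniqueness.** Two solutions with the same data have the same time derivatives at $t=0$. Take the first as $(U^*,\Theta^*)$, and write the second as $U^*+v$, with $v$ flat. Let $\tilde v$ be a Seeley extension in time of $v|_{t\le\varepsilon}$. Its norms are bounded by those of $v|_{t\le\varepsilon}$, uniformly in $\varepsilon$, and they tend to $0$ with $\varepsilon$.

By uniqueness in Lemma 3, $\Phi(U^*+\tilde v)=0$ for $t\le\varepsilon$. On that interval, $\Phi'(U^*)\tilde v$ therefore equals minus the quadratic Taylor remainder. Both parts of Proposition 5, followed by interpolation, give for a fixed $d'$
$$\|\tilde v\|_{2,0}\le C\|\tilde v\|_{2,d'}^2\le C'\|\tilde v\|_{2,0}\,\|\tilde v\|_{2,2d'}.$$
So $\tilde v=0$ for small $\varepsilon$. A solution provides compatible data at each time. Restarting at the last time up to which the two solutions agree proves uniqueness on the whole interval.

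**Continuous dependence.** For a convergent sequence of data, use the same cutoffs in Borel's lemma for every term. Then $(U^*,\Theta^*)$ converges in $\mathcal A^2$, the function $m$ converges in $\mathcal A^1$, and all the constants above are uniform.

The map $\Phi$ is jointly continuous in these parameters and $v$. By the resolvent identity, so is the inverse of $\Phi'$. Apply the existence argument to the spaces of convergent sequences in $E$ and $E'$, with supremum norms and with all operators acting termwise. The result is a convergent sequence of solutions on one interval $[0,T]$. Its limit solves the limit problem, so it is the unique solution of that problem. ∎

## 7. Proof of Theorem 2

We construct a formal solution in powers of the distance $\mathsf d$ to the moving boundary. Its coefficients are formal power series in $t$ with coefficients in $C^\infty(\Gamma)$.

Let $Q^{(0)}=|\nabla\theta_0|\circ\eta_0$ on $\Gamma$. Let $\mathbf x(t,\omega)$ be the formal solution of
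$$\mathbf x_{tt}=(\alpha+1)Q^{(0)}\mathbf n,\qquad\mathbf x(0)=\eta_0|_\Gamma,\qquad\mathbf x_t(0)=u_0\circ\eta_0|_\Gamma, \tag{17}$$
where $\mathbf n$ is the outward unit normal of $\mathbf x(t,\cdot)$. Use the coordinates $x=\mathbf x-\mathsf d\,\mathbf n$, with Jacobian $\mathsf J$. We seek
$$\theta=\mathsf d\,Q,\qquad D_t=\partial_t+V\cdot\partial_\omega+W\,\mathsf d\,\partial_{\mathsf d},\qquad u=D_tx .$$
Each of $Q,V,W,s$ is to be a series $\sum_\lambda(\cdot)^{(\lambda)}\mathsf d^\lambda$, with $V^{(0)}=0$. The exponents range over
$$\mathcal I=\{i+l(\alpha+2):i,l\in\mathbb N_0\}.$$
This set is locally finite and closed under addition, and $\mathcal I\cap[0,2)=\{0,1\}$.

In these variables
$$\operatorname{div}u=\mathsf J^{-1}\big(\partial_t\mathsf J+\partial_\omega\cdot(\mathsf JV)+\partial_{\mathsf d}(\mathsf J\,\mathsf d\,W)\big),\qquad D_t\theta/\theta=W+D_tQ/Q .$$
The equations are
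$$\kappa\,\mathsf d\,\Delta(\mathsf d\,Q)=\mathsf d^{\alpha+2}Q^{\alpha+1}e^s\big(c_vD_t\theta/\theta+\operatorname{div}u\big),$$
$$D_tu+(\alpha+1)\nabla\theta+\theta\nabla s=0,\qquad D_ts+\alpha D_t\theta/\theta+\operatorname{div}u=0 .$$

At order $\mathsf d^0$, the heat equation is trivial and the momentum equation is (17). The mass equation is
$$(1+\alpha)W^{(0)}=-\partial_t\big(s^{(0)}+\log\mathsf J|_{\mathsf d=0}\big).$$
We choose $s^{(0)}$ with the initial value given by $s_0$. Its first time derivative is free, so $W^{(0)}|_{t=0}$ can be prescribed.

Let $\lambda>0$, and suppose all coefficients of lower index are known. At order $\mathsf d^\lambda$ we solve in the following order.

1. The heat equation determines $\kappa\lambda(\lambda+1)Q^{(\lambda)}$.
2. The tangential momentum equation is a first-order linear ODE in $t$ for $V^{(\lambda)}$, with free initial value. It contains no $\omega$-derivative of $V^{(\lambda)}$, since $V^{(0)}=0$.
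3. The normal momentum equation determines $\lambda Q^{(0)}s^{(\lambda)}$.
4. The mass equation determines $(\lambda+1+\alpha)W^{(\lambda)}$.

The coefficient $W^{(\lambda)}$ does not occur in steps 2 and 3, because $\mathsf d\,\partial_{\mathsf d}$ annihilates terms of order zero. This produces a formal solution. On the boundary,
$$\partial_{\mathsf d}u=-\mathbf n_t+V^{(1)}\cdot\partial_\omega\mathbf x-W^{(0)}\mathbf n .$$
We choose the initial values of $V^{(1)}$ and $W^{(0)}$ so that this equals $\partial_{\mathsf d}u_0$ at $t=0$.

By Borel's lemma there are functions $(\hat u,\hat\theta,\hat s)$ near $\partial\Omega_0$ whose termwise differentiable asymptotic expansions are these series at $t=0$. The material derivatives that (1) assigns to them are computed by spatial differentiation, algebraic operations and division by $\rho$ or $\theta$. These operations respect asymptotic expansions. So the material derivatives have the same expansions as $D_t^lu$, $D_t^l\theta$ and $D_t^ls$ for the formal solution.

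All exponents in those expansions lie in $\mathcal I$, and $D_t^l\theta$ has no term of order zero. Hence, after composition with $\eta_0$, all these functions are of class $\mathcal A^2$ near $\Gamma$, and $\Theta_l|_\Gamma=0$.

Finally, glue $(\hat u,\hat\theta,\hat s)$ to $(u_0,\theta_0,s_0)$ with the cutoff $\chi(2\mathsf d/\varepsilon)$. The glued data are compatible, since they are smooth inside and equal $(\hat u,\hat\theta,\hat s)$ near the boundary. The differences $\hat u-u_0$ and $\hat\theta-\theta_0$ are $O(\mathsf d^2)$ with gradients $O(\mathsf d)$, and $\hat s-s_0=O(\mathsf d)$. So the change is $O(\varepsilon)$ in $C^1\times C^1\times C^0$. ∎
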